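\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\RHom}{\mathsf{RHom}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{\mathsf{Stab}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\newcommand{\GLt}{\widetilde{\mathrm{GL}}{}^{+}_2(\mathbb{R})}
\newcommand{\Db}{\mathsf{D}^b}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\ii}{\sqrt{-1}\,}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
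\newtheorem{rmk}[definition]{Remark}
\newtheorem{warning}[definition]{Warning}
\newtheorem{porism}[definition]{Porism}
\newtheorem{situation}[definition]{Situation}
\newtheorem{construction}[definition]{Construction}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}

\begin{document}

\title{Non-contractible spaces of stability conditions on flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of Bridgeland stability conditions on the variety of complete flags in $\Cb^N$, where $N\geq 29$, has a connected component which is neither contractible nor aspherical. The same holds for a toric Fano variety in every dimension at least $28$. The contractibility conjecture for spaces of stability conditions therefore fails for Fano varieties, and even for homogeneous ones. The obstruction is a free action of complex conjugation, which we construct by showing that gluing of $t$-structures on an arrow category is commutative up to homotopy.
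\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex variety whose derived category $\Db(X)$ has a full exceptional collection. Its Grothendieck group $K(X)$ is free of finite rank. We write $\Stab(X)$ for the complex manifold of Bridgeland stability conditions on $\Db(X)$ which satisfy the support property with respect to $K(X)$ (see \cite{bridgeland,bms}).

A folklore conjecture predicts that every connected component of the space of stability conditions on a smooth projective variety is contractible. This article disproves it for Fano varieties. Our examples are the variety $\Fl_N$ of complete flags in $\Cb^N$, and the powers of the Hirzebruch surface $\mathbb{F}_1$. These varieties have split real forms, so complex conjugation acts on their coherent sheaves, and thereby on their stability conditions.

The three parts of the following theorem are proved in Theorems \ref{thm:a} \& \ref{thm:b} and Porism \ref{porism}.

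\begin{theorem}\label{main}
Let $X$ be either the flag variety $\Fl_N$ with $N\geq 2k+1$, or the toric Fano variety $(\mathbb{F}_1)^k$.
\begin{itemize}
\item[(a)] If $k\geq 13$, then complex conjugation preserves a connected component of $\Stab(X)$ and acts on it without fixed points. This component is not contractible.
\item[(b)] If $k\geq 14$, the component can be chosen such that conjugation lifts to an involution of its universal cover. It then has a non-zero homotopy group $\pi_j$ for some $j\geq 2$.
\item[(c)] In both cases the component can be chosen to contain a stability condition whose heart is the extension closure of a full exceptional collection.
\end{itemize}
\end{theorem}

The same conclusions hold for the full flag variety of every simple group of rank at least $29$, and for a toric Fano variety in every dimension at least $28$ (Corollary \ref{cor:more}).

\begin{rmk}
Conjugation acts trivially on a component which contains the stability conditions attached to an exceptional collection of line bundles. The components of Theorem \ref{main} are therefore different from these, about whose topology we make no claim. Our argument also does not determine the integer $j$ in (b).

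The numbers $13$ and $14$ arise as $v+1$ and $v+2$, where $v=12$ is the number of vertices in a triangulation of the lens space $L(3,1)$. We do not expect them to be optimal.
\end{rmk}

The conjecture is supported by many computations. It holds for curves \cite{bridgeland,macri,okada}. The distinguished component is contractible for $\Pb^2$ by work of Li \cite{li}, and for K3 surfaces of Picard rank one by work of Bayer--Bridgeland \cite{bb}. Among categories with a full exceptional collection, contractibility is also known for Dynkin quivers \cite{qw} and Kronecker quivers \cite{dk}. For arbitrary triangulated categories it fails, as one sees from Haiden's description of certain stability spaces in terms of quadratic differentials \cite{haiden}.

Fano varieties with a full exceptional collection seem to be the most favourable case. Their stability spaces are expected to be closely related to semisimple Frobenius manifolds \cite{spaces}, whose canonical coordinates vary in an aspherical configuration space. Furthermore, all their autoequivalences are standard \cite{bo}, so the topology of $\Stab(X)$ cannot be constrained by a large group of spherical twists. We do not know of an earlier non-contractible component for a Fano variety.

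Our starting point is that a symmetry which acts trivially on the Grothendieck group fixes either all points of a component or none of them. Symmetries of this kind have been used to prove failures of \emph{connectedness}. The closest precedent is due to Dugas \cite{dugas}, who twists by a spherical module which is not invariant under an automorphism, and obtains algebras which are not silting connected. In the work of Chang--Haiden--Schroll \cite{chs}, the hyperelliptic involution underlies the failure of transitivity for the braid group action on exceptional collections. Subsection \ref{ssec:lens} applies Dugas's idea to local systems on a lens space.

To obstruct \emph{contractibility} one needs a point which is moved by the symmetry and can nonetheless be joined to its image. Section \ref{sec:paths} provides a general source of such points. Two $t$-structures $\sigma$ and $\tau$ on a category glue to a $t$-structure $\G(\sigma,\tau)$ on its arrow category. We construct a path from $\G(\sigma,\tau)$ to $\G(\tau,\sigma)$, even if $\sigma$ and $\tau$ belong to different components. For $\tau=\bar\sigma$ this path joins a $t$-structure to its conjugate, which leads to (a). The path is natural in $\sigma$ and $\tau$, and it is null-homotopic when $\sigma=\tau$. After passing to the arrow category a second time, these two properties yield (b).

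\subsubsection*{Methods}

The proof depends on the following results from the literature:
\begin{itemize}
\item Bridgeland's deformation theorem, and his description of stability conditions with a heart of finite length,
\item gluing of $t$-structures, due to Beilinson--Bernstein--Deligne,
\item the spherical twists of Seidel--Thomas,
\item Bott's theorem and Orlov's projective bundle formula.
\end{itemize}
To these we add three ingredients:
\begin{itemize}
\item a groupoid of $t$-structures which maps to the fundamental groupoid of $\Stab$, and on which gluing is a functor (\ref{ssec:groupoid} and \ref{ssec:functor}),
\item commutativity of gluing on an arrow category (\ref{ssec:main}),
\item an embedding of the derived category of a commutative cube into that of a flag variety (Section \ref{sec:cubes}).
\end{itemize}
The groupoid is a variant of the exchange graphs and groupoids of \cite{woolf,qw,kq}. The second item uses the rotational symmetry of the category of exact triangles, for which see \cite{dyk}. The way it enters the proof of (b) is modelled on the Eckmann--Hilton argument.

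\section{Preliminaries}\label{sec:prelim}

\subsection{Stability conditions and algebraic $t$-structures}

Let $\Cc$ be a triangulated category whose Grothendieck group $K(\Cc)$ is free of finite rank. We denote by $\Stab(\Cc)$ the space of stability conditions $(Z,\Pc)$ which satisfy the support property with respect to $K(\Cc)$. A stability condition will also be specified as a pair $(\Ac,Z)$, where $\Ac=\Pc(0,1]$ is its heart. The connected group $\GLt$ acts continuously on $\Stab(\Cc)$. Every exact autoequivalence of $\Cc$, linear over the base field or not, acts by a homeomorphism commuting with $\GLt$.

\begin{theorem}[Bridgeland]\label{thm:bridgeland}
\begin{itemize}
\item[(a)] The space $\Stab(\Cc)$ is Hausdorff, and $(Z,\Pc)\mapsto Z$ is a local homeomorphism to $\Hom(K(\Cc),\Cb)$.
\item[(b)] Let $\Ac$ be the heart of a bounded $t$-structure, and assume that it has finite length. Every homomorphism $Z$ sending the simple objects of $\Ac$ to the open upper half-plane defines a point $(\Ac,Z)$ of $\Stab(\Cc)$, which depends continuously on $Z$.
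\end{itemize}
\end{theorem}
\begin{proof}
See \cite[Theorem 1.2]{bridgeland} and \cite[Appendix A]{bms} for (a), and \cite[Lemma 5.2]{spaces} for (b).
\end{proof}

\begin{warning}
The letters $\sigma,\tau,\upsilon,\rho,\nu$ denote $t$-structures rather than stability conditions. We identify a $t$-structure with its aisle $\Cc^{\leq 0}$. In particular, $\sigma[1]\subset\sigma$.
\end{warning}

\begin{definition}
A $t$-structure $\sigma$ is \emph{algebraic} if it is bounded and its heart $\Ac_\sigma$ has finite length. A homomorphism $\theta\colon K(\Cc)\to\Rb$ is \emph{$\sigma$-positive} if $\theta(S)>0$ for every simple object $S$ of $\Ac_\sigma$.
\end{definition}

The simple objects of an algebraic heart form a basis of $K(\Cc)$, so there are finitely many. This has two consequences which we use throughout. If $\theta$ is $\sigma$-positive and $\eta$ is arbitrary, then $M\theta+\eta$ is $\sigma$-positive for $M\gg0$. If $\sigma$ and $\tau$ are algebraic, then $\tau[n]\subset\sigma$ for $n\gg0$.

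\begin{definition}
For an algebraic $t$-structure $\sigma$ we put
$$V_\sigma=\{(Z,\Pc)\in\Stab(\Cc)\mid \Ac_\sigma\subset\Pc(t,t+1)\text{ for some }t\in\Rb\}.$$
We let $x_\sigma\in V_\sigma$ be the stability condition with heart $\Ac_\sigma$ and $Z(S)=\sqrt{-1}$ for every simple object $S$.
\end{definition}

\begin{lemma}\label{lemma:V}
The set $V_\sigma$ is contractible and stable under $\GLt$.
\end{lemma}
\begin{proof}
The heart of a bounded $t$-structure cannot properly contain another such heart. Thus $\Ac_\sigma\subset\Pc(t,t+1)$ implies $\Ac_\sigma=\Pc(t,t+1]$, and the simple objects $S_1,\dots,S_r$ of $\Ac_\sigma$ are stable. If $\phi_a$ denotes the phase of $S_a$, the numbers $u_a=\log|Z(S_a)|+\pi\ii\phi_a$ satisfy $|\mathrm{Im}(u_a-u_b)|<\pi$. By Theorem \ref{thm:bridgeland}(b) and rotation, every tuple satisfying these inequalities arises from exactly one point of $V_\sigma$, which depends continuously on it. Hence $V_\sigma$ is homeomorphic to a convex subset of $\Cb^r$.

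The second assertion holds because $\GLt$ relabels phases by increasing bijections which commute with $t\mapsto t+1$.
\end{proof}

\subsection{Gluing of $t$-structures (after Beilinson, Bernstein and Deligne)}

\begin{situation}\label{sit:recollement}
Let $i_*\colon\Bc\to\Cc$ be the inclusion of an admissible subcategory, with left adjoint $i^*$ and right adjoint $i^!$. Let $j^*\colon\Cc\to\Qc$ be the Verdier quotient by $\Bc$, and $j_*$ its right adjoint. For $t$-structures $\sigma$ on $\Qc$ and $\tau$ on $\Bc$ we put
$$\G(\sigma,\tau)=\{E\in\Cc\mid j^*E\in\sigma\text{ and }i^*E\in\tau\}.$$
\end{situation}

\begin{theorem}[Beilinson--Bernstein--Deligne]\label{thm:bbd}
\begin{itemize}
\item[(a)] The subcategory $\G(\sigma,\tau)$ is a $t$-structure, for which $i_*$ and $j^*$ are $t$-exact and $i^!$ is left $t$-exact. It determines $\sigma$ and $\tau$.
\item[(b)] The simple objects of its heart are the objects $i_*S$, for $S\in\Ac_\tau$ simple, and $j_{!*}S'$, for $S'\in\Ac_\sigma$ simple. Here $j_{!*}S'$ is the unique object $E$ with $j^*E\simeq S'$, $i^*E\in\Bc^{\leq-1}$ and $i^!E\in\Bc^{\geq1}$.
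\item[(c)] If $\sigma$ and $\tau$ are algebraic, then so is $\G(\sigma,\tau)$.
\end{itemize}
\end{theorem}
\begin{proof}
Parts (a) and (b) are contained in \cite[Section 1.4]{bbd}, see in particular 1.4.10, 1.4.24 and 1.4.26. Part (c) is a well-known consequence (compare \cite{lvy}). Boundedness is clear, and we show that an object $E$ of the heart has finite length by induction on the length of $j^*E$. Since $\Ac_\sigma$ is the Serre quotient of the heart by $\Ac_\tau$, it suffices to consider the case where $j^*E$ is zero or simple. In the first case $E$ lies in $i_*\Ac_\tau$. In the second it has a filtration whose graded pieces are $j_{!*}j^*E$ and two objects of $i_*\Ac_\tau$.
\end{proof}

\subsection{Complex conjugation}

For a finite poset $P$ we denote by $\Db(P)$ the bounded derived category of functors from $P$ to finite-dimensional complex vector spaces. Its indecomposable projective objects form a full exceptional collection, whose endomorphism algebra is the incidence algebra of $P$. We write $Q_k=\{0<1\}^k$ for the poset of subsets of $\{1,\dots,k\}$.

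\begin{situation}\label{sit:real}
Let $\Cc$ be either $\Db(P)$ for a finite poset $P$, or $\Db(X)$ for the complexification $X$ of a smooth projective real variety. We assume that $\Cc$ has a full exceptional collection which is defined over $\Rb$, that is, whose members are complexifications of real objects.
\end{situation}

Complex conjugation is an antilinear exact autoequivalence $E\mapsto\bar E$ of $\Cc$, whose square is isomorphic to the identity. It induces involutions $\sigma\mapsto\bar\sigma$ of the set of algebraic $t$-structures and $x\mapsto\bar x$ of $\Stab(\Cc)$. We call $\sigma$ \emph{real} if $\bar\sigma=\sigma$. The exceptional collection is a basis of $K(\Cc)$, so conjugation acts trivially on $K(\Cc)$. Consequently, $x$ and $\bar x$ have the \emph{same} central charge.

\begin{lemma}\label{lemma:rigid}
In Situation \ref{sit:real}, the fixed locus of conjugation is a union of connected components of $\Stab(\Cc)$.
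\end{lemma}
\begin{proof}
It is closed because $\Stab(\Cc)$ is Hausdorff. Let $x$ be a fixed point, and let $W$ be an open neighbourhood of $x$ on which the central charge is injective. Then every point of the neighbourhood $W\cap\bar W$ is fixed.
\end{proof}

\begin{definition}\label{defi:contains}
We say that $\Cc$ \emph{contains} the poset $P$ if it has a full exceptional collection defined over $\Rb$, with a strong subcollection $(E_p)_{p\in P}$ whose real endomorphism algebra is that of the indecomposable projective real representations of $P$.
\end{definition}

For example, $\Db(Q)$ contains every subposet of $Q$. Likewise, a category which contains $Q_k$ contains $Q_l$ for all $l\leq k$.

\begin{lemma}\label{lemma:contains}
If $\Cc$ contains $P$, there is an admissible embedding $\Db(P)\to\Cc$ which commutes with conjugation, and whose quotient $\Qc$ has a real algebraic $t$-structure.
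\end{lemma}
\begin{proof}
The subcategory $\Bc$ generated by the $E_p$ is admissible, and $\RHom(\bigoplus_pE_p,-)$ identifies it with $\Db(P)$ by \cite{bondal}. This functor is defined over $\Rb$.

By mutating the remaining members of the collection to one side of the $E_p$, we obtain a full exceptional collection of $\Qc$. Mutation preserves the property of being defined over $\Rb$. Each member $F$ generates a category with a real algebraic $t$-structure, whose heart consists of the direct sums of copies of $F$. Gluing these one after the other yields an algebraic $t$-structure on $\Qc$. It is real, since conjugation preserves all the subcategories involved, and hence commutes with the adjoints of their inclusions.
\end{proof}

\section{Gluing paths of $t$-structures}\label{sec:paths}

From now on all $t$-structures are assumed to be algebraic.

\subsection{A groupoid of $t$-structures}\label{ssec:groupoid}

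\begin{definition}\label{defi:groupoid}
\begin{itemize}
\item[(a)] An \emph{edge} $\sigma\to\tau$ is a pair of $t$-structures with $\sigma\supset\tau\supset\sigma[1]$.
\item[(b)] A \emph{linear triple} is a triple $(\sigma,\tau,\upsilon)$ with $\sigma\supset\tau\supset\upsilon\supset\sigma[1]$, for which there exist a $\sigma$-positive $\theta_\sigma$, a $\tau$-positive $\theta_\tau$ and a $\upsilon$-positive $\theta_\upsilon$ satisfying
$$\theta_\tau=\theta_\sigma+\theta_\upsilon.$$
\item[(c)] The groupoid $\Pi(\Cc)$ has the algebraic $t$-structures as objects. It is generated by the edges, subject to the relation $(\tau\to\upsilon)\circ(\sigma\to\tau)=(\sigma\to\upsilon)$ for every linear triple.
\end{itemize}
\end{definition}

Exact autoequivalences act on $\Pi(\Cc)$. We abbreviate $\Pi(\Db(P))$ to $\Pi(P)$, and denote the edge $\sigma\to\sigma[1]$ by $\Delta_\sigma$.

\begin{lemma}\label{lemma:degenerate}
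For every edge $\sigma\to\tau$, the triples $(\sigma,\sigma,\tau)$, $(\sigma,\tau,\tau)$ and $(\sigma,\tau,\sigma[1])$ are linear. The edge $\sigma\to\sigma$ is the identity, and $\Delta$ is a natural isomorphism from the identity functor of $\Pi(\Cc)$ to the shift.
\end{lemma}
\begin{proof}
Let $\theta$ be $\sigma$-positive and $\theta'$ be $\tau$-positive. For $M\gg0$, the three triples are seen to be linear by means of
$$(M\theta,\;M\theta+\theta',\;\theta'),\qquad(\theta,\;\theta+M\theta',\;M\theta'),\qquad(M\theta,\;\theta',\;\theta'-M\theta).$$
The triple $(\sigma,\sigma,\sigma)$ shows that $\sigma\to\sigma$ is the identity. Finally, let $e$ be the edge $\sigma\to\tau$, and let $f$ be the edge $\tau\to\sigma[1]$. The linear triples $(\sigma,\tau,\sigma[1])$ and $(\tau,\sigma[1],\tau[1])$ give
$$e[1]\circ\Delta_\sigma=e[1]\circ f\circ e=\Delta_\tau\circ e.\qedhere$$
\end{proof}

\begin{construction}\label{const:path}
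Let $\sigma\to\tau$ be an edge. For $\theta$ which is $\sigma$-positive and $\theta'$ which is $\tau$-positive, Theorem \ref{thm:bridgeland}(b) provides a stability condition
$$y_{\sigma}(\theta,\theta')=(\Ac_\sigma,\;-\theta'+\ii\theta).$$
We check that its slicing $\Pc$ satisfies
\begin{equation}\label{eqn:tilt}
\Ac_\tau\subset\Pc(\tfrac12,\tfrac32).
\end{equation}
Since $\sigma\supset\tau\supset\sigma[1]$, there is a torsion pair $(\Tc,\Fc)$ in $\Ac_\sigma$ such that $\Ac_\tau$ is the extension closure of $\Fc[1]$ and $\Tc$ (see \cite{hrs,woolf}). Hence $\theta'$ is positive on non-zero objects of $\Tc$, and negative on non-zero objects of $\Fc$. The last Harder--Narasimhan factor of an object of $\Tc$ is a quotient, so it lies in $\Tc$. This gives $\Tc\subset\Pc(\frac12,1)$. Dually $\Fc\subset\Pc(0,\frac12)$, and \eqref{eqn:tilt} follows.

Let $Y_{\sigma\tau}$ be the union of the $\GLt$-orbits of the points $y_\sigma(\theta,\theta')$. It is path-connected, because the pairs $(\theta,\theta')$ form a convex set. By \eqref{eqn:tilt} and Lemma \ref{lemma:V} it is contained in $V_\sigma\cap V_\tau$. We associate with the edge a path which runs inside $V_\sigma$ from $x_\sigma$ to a point of $Y_{\sigma\tau}$, and then inside $V_\tau$ to $x_\tau$. As $V_\sigma$ and $V_\tau$ are contractible, its homotopy class does not depend on any choices.
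\end{construction}

\begin{proposition}\label{prop:realisation}
Construction \ref{const:path} defines a functor from $\Pi(\Cc)$ to the fundamental groupoid of $\Stab(\Cc)$, which sends $\sigma$ to $x_\sigma$. It is injective on objects and commutes with exact autoequivalences.
\end{proposition}
\begin{proof}
Only the relations have to be verified. Let $(\sigma,\tau,\upsilon)$ be a linear triple, with $\theta_\tau=\theta_\sigma+\theta_\upsilon$. We claim that $y=y_\sigma(\theta_\sigma,\theta_\upsilon)\in Y_{\sigma\upsilon}$ also lies in $Y_{\sigma\tau}$ and $Y_{\tau\upsilon}$.

The shear $a+\ii b\mapsto(a-b)+\ii b$ lifts to an element of $\GLt$ which does not change hearts. It sends $y$ to $y_\sigma(\theta_\sigma,\theta_\tau)$, whence $y\in Y_{\sigma\tau}$. By \eqref{eqn:tilt}, lowering all phases of $y_\sigma(\theta_\sigma,\theta_\tau)$ by $\frac12$ produces $(\Ac_\tau,\theta_\sigma+\ii\theta_\tau)$. The shear sends this point to $y_\tau(\theta_\tau,\theta_\upsilon)$, whence $y\in Y_{\tau\upsilon}$.

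Choose paths $c_\sigma$, $c_\tau$, $c_\upsilon$ from $y$ to $x_\sigma$, $x_\tau$, $x_\upsilon$, inside $V_\sigma$, $V_\tau$, $V_\upsilon$ respectively. The three edges are sent to $c_\tau\circ c_\sigma^{-1}$, $c_\upsilon\circ c_\tau^{-1}$ and $c_\upsilon\circ c_\sigma^{-1}$, so the relation holds.
\end{proof}

\subsection{Functoriality of gluing}\label{ssec:functor}

\begin{proposition}\label{prop:functor}
In Situation \ref{sit:recollement} there is a functor
$$\G\colon\Pi(\Qc)\times\Pi(\Bc)\to\Pi(\Cc),$$
which sends a pair of edges $(\sigma\to\sigma',\tau\to\tau')$ to the edge $\G(\sigma,\tau)\to\G(\sigma',\tau')$.
\end{proposition}
\begin{proof}
Gluing preserves inclusions, and $\G(\sigma[1],\tau[1])=\G(\sigma,\tau)[1]$. It therefore sends pairs of edges to edges.

Let $(\sigma_0,\sigma_1,\sigma_2)$ and $(\tau_0,\tau_1,\tau_2)$ be linear triples, with positive homomorphisms $\theta_1=\theta_0+\theta_2$ and $\eta_1=\eta_0+\eta_2$. Put
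$$\zeta_a=M\,\theta_a\circ j^*+\eta_a\circ i^*.$$
On a simple object $i_*S$ of the heart of $\G(\sigma_a,\tau_a)$, this takes the value $\eta_a(S)>0$. On a simple object $j_{!*}S'$ it takes the value $M\theta_a(S')+\eta_a(i^*j_{!*}S')$, which is positive for $M\gg0$. Since $\zeta_1=\zeta_0+\zeta_2$, the $t$-structures $\G(\sigma_a,\tau_a)$ form a linear triple.

Taking one of the two triples to be constant, we see that $\G$ is a functor in each variable separately. Now let $e\colon\sigma\to\sigma'$ and $f\colon\tau\to\tau'$ be edges. The triples $(\sigma,\sigma',\sigma')$ and $(\tau,\tau,\tau')$ are linear by Lemma \ref{lemma:degenerate}. Hence $\G(\id,f)\circ\G(e,\id)$ is the edge $\G(\sigma,\tau)\to\G(\sigma',\tau')$. By symmetry, so is $\G(e,\id)\circ\G(\id,f)$. Thus $\G$ is a functor on the product.
\end{proof}

\begin{corollary}\label{cor:transfer}
If $\Cc$ contains $P$, there is a functor $\Pi(P)\to\Pi(\Cc)$ which is injective on objects and commutes with conjugation.
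\end{corollary}
\begin{proof}
Take $\G(\sigma,-)$, where $\sigma$ is the real $t$-structure of Lemma \ref{lemma:contains}.
\end{proof}

\subsection{Main construction}\label{ssec:main}

\begin{situation}\label{sit:arrow}
Let $P$ be a finite poset, and put $P^+=P\times\{0<1\}$. An object of $\Db(P^+)$ is represented by a morphism $E=(E'\to E'')$ of complexes of representations of $P$. We define exact functors $p_m\colon\Db(P^+)\to\Db(P)$, for $m\in\Zb$, by
$$p_1E=E',\qquad p_2E=E'',\qquad p_3E=\mathrm{cone}(E'\to E''),\qquad p_{m+3}E=p_mE[1].$$
They commute with conjugation, and fit into exact triangles
\begin{equation}\label{eqn:triangle}
p_{m-1}E\to p_mE\to p_{m+1}E\to p_{m-1}E[1].
\end{equation}
\end{situation}

\begin{lemma}\label{lemma:three}
For every $m\in\Zb$ we are in Situation \ref{sit:recollement}, with $\Cc=\Db(P^+)$, $\Bc=\Qc=\Db(P)$, and
$$j^*=p_m,\qquad i^!=p_{m+1},\qquad i^*=p_{m+2}.$$
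\end{lemma}
\begin{proof}
Up to shift it suffices to treat $m=0,1,2$. We define $i_*B$ to be $(B\xrightarrow{\id}B)$, $(0\to B)$ and $(B[-1]\to0)$, respectively. In each case $i_*$ identifies $\Db(P)$ with the kernel of $p_m$. The complex $\RHom(E,F)$ is the fibre of
$$\RHom(E',F')\oplus\RHom(E'',F'')\to\RHom(E',F''),$$
and substituting $i_*B$ for $E$ or $F$ yields the asserted adjoints. Applied to $m-1$ and $m-2$, this also shows that $p_m$ has fully faithful adjoints on both sides. It is therefore a Verdier quotient.
\end{proof}

By Proposition \ref{prop:functor} we obtain functors $\G_m\colon\Pi(P)\times\Pi(P)\to\Pi(P^+)$. They commute with conjugation, are injective on objects, and are given by
$$\G_m(\sigma,\tau)=\{E\mid p_mE\in\sigma\text{ and }p_{m+2}E\in\tau\}.$$
By definition of the $p_m$, we have an equality of functors
\begin{equation}\label{eqn:period}
\G_0(\sigma,\tau)=\G_3(\sigma[1],\tau[1]).
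\end{equation}

\begin{lemma}\label{lemma:exchange}
If $\tau\subset\sigma$, then $\G_m(\sigma,\tau[1])=\G_{m-1}(\tau,\sigma)$.
\end{lemma}
\begin{proof}
The left-hand side is defined by the conditions $p_{m-1}E\in\tau$ and $p_mE\in\sigma$. The right-hand side is defined by $p_{m-1}E\in\tau$ and $p_{m+1}E\in\sigma$. If $p_{m-1}E\in\tau$, then the two outer terms of \eqref{eqn:triangle} lie in $\sigma$. As $\sigma$ is closed under extensions, $p_mE\in\sigma$ is then equivalent to $p_{m+1}E\in\sigma$.
\end{proof}

\begin{construction}\label{const:gamma}
Let $\sigma$ and $\tau$ be arbitrary $t$-structures on $\Db(P)$, and choose $n\geq0$ with $\tau[n]\subset\sigma$. We write $\Delta^n\colon\tau\to\tau[n]$ for the composition of $n$ edges $\Delta$. Using Lemma \ref{lemma:exchange}, we define $\gamma^m_{\sigma,\tau}$ to be the composition
$$\G_m(\sigma,\tau)\xrightarrow{\G_m(\id,\Delta^{n+1})}\G_m(\sigma,\tau[n+1])=\G_{m-1}(\tau[n],\sigma)\xrightarrow{\G_{m-1}(\Delta^n,\id)^{-1}}\G_{m-1}(\tau,\sigma).$$
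Replacing $n$ by $n+1$ inserts the edge $\G_m(\sigma,\tau[n+1])\to\G_m(\sigma,\tau[n+2])$, followed by the inverse of the edge $\G_{m-1}(\tau[n],\sigma)\to\G_{m-1}(\tau[n+1],\sigma)$. These two edges have the same endpoints, so they are equal. Hence $\gamma^m_{\sigma,\tau}$ is independent of $n$.
\end{construction}

\begin{theorem}\label{thm:commutative}
In Situation \ref{sit:arrow} there are isomorphisms
$$s_{\sigma,\tau}\colon\G_3(\sigma,\tau)\to\G_3(\tau,\sigma)$$
in $\Pi(P^+)$, which are natural in $(\sigma,\tau)\in\Pi(P)\times\Pi(P)$ and satisfy $s_{\sigma,\sigma}=\id$.
\end{theorem}
\begin{proof}
We first show that $\gamma^m$ is natural. It suffices to consider a pair of edges $e\colon\sigma\to\sigma'$ and $f\colon\tau\to\tau'$. Choose $n$ with $\tau[n]\subset\sigma'$. This $n$ can be used in Construction \ref{const:gamma} for both $(\sigma,\tau)$ and $(\sigma',\tau')$. The edges $\G_m(e,f[n+1])$ and $\G_{m-1}(f[n],e)$ have the same endpoints by Lemma \ref{lemma:exchange}, so they agree. Naturality of $\Delta$ (Lemma \ref{lemma:degenerate}) now gives
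$$\gamma^m_{\sigma',\tau'}\circ\G_m(e,f)=\G_{m-1}(f,e)\circ\gamma^m_{\sigma,\tau}.$$

In view of \eqref{eqn:period}, we may define the natural isomorphism $s_{\sigma,\tau}$ as the composition
$$\G_3(\sigma,\tau)\xrightarrow{\gamma^3}\G_2(\tau,\sigma)\xrightarrow{\gamma^2}\G_1(\sigma,\tau)\xrightarrow{\gamma^1}\G_0(\tau,\sigma)\xrightarrow{\G_3(\Delta,\Delta)^{-1}}\G_3(\tau,\sigma).$$

It remains to compute $s_{\sigma,\sigma}$. Put $\sigma_m=\G_m(\sigma,\sigma)$. Taking $n=0$ in Construction \ref{const:gamma}, we find that $\gamma^m_{\sigma,\sigma}$ is the edge $\sigma_m\to\sigma_{m-1}$. In particular,
$$\sigma_3\supset\sigma_2\supset\sigma_1\supset\sigma_0=\sigma_3[1].$$
\begin{claim}
The triple $(\sigma_3,\sigma_2,\sigma_1)$ is linear.
\end{claim}
Let $E$ be a non-zero object of the heart of $\sigma_m$. Then $p_mE\in\Ac_\sigma$, because $j^*=p_m$ is $t$-exact. The object $p_{m+1}E$ lies in $\sigma$, being an extension of $p_mE$ and $p_{m+2}E$. Since $i^!=p_{m+1}$ is left $t$-exact, it lies in $\Ac_\sigma$ as well. The two objects cannot both vanish. For a $\sigma$-positive $\theta$, the homomorphism
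$$\eta_m=\theta\circ p_m+\theta\circ p_{m+1}$$
is therefore $\sigma_m$-positive. By \eqref{eqn:triangle} we have $\eta_2=\eta_3+\eta_1$, which proves the claim.

The claim shows that $\gamma^2_{\sigma,\sigma}\circ\gamma^3_{\sigma,\sigma}$ is the edge $\sigma_3\to\sigma_1$. The triple $(\sigma_3,\sigma_1,\sigma_3[1])$ is linear by Lemma \ref{lemma:degenerate}, so composing further with $\gamma^1_{\sigma,\sigma}$ gives the edge $\sigma_3\to\sigma_3[1]$. By Proposition \ref{prop:functor} this edge equals $\G_3(\Delta,\Delta)$. Hence $s_{\sigma,\sigma}=\id$.
\end{proof}

\begin{corollary}\label{cor:EH}
For every automorphism $\ell$ of an object of $\Pi(P)$ we have $\G_3(\ell,\ell^{-1})=\id$.
\end{corollary}
\begin{proof}
Naturality of $s$, together with $s_{\sigma,\sigma}=\id$, gives $\G_3(\ell,\id)=\G_3(\id,\ell)$.
\end{proof}

\section{Conjugate $t$-structures on commutative cubes}\label{sec:conjugate}

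\subsection{A $t$-structure which is not real}\label{ssec:lens}

The lens space $L(3,1)=S^3/\mu_3$ has a simplicial triangulation with $12$ vertices (see \cite{bs} and the tables in \cite{lss}). We denote the poset of its simplices by $P_L$. It is a subposet of $Q_{12}$. Any other triangulation would serve equally well, at the cost of larger constants in Theorem \ref{main}.

\begin{proposition}\label{prop:lens}
There is an algebraic $t$-structure $\sigma$ on $\Db(Q_{12})$ with $\bar\sigma\neq\sigma$.
\end{proposition}
\begin{proof}
By Corollary \ref{cor:transfer} it suffices to find such a $t$-structure on $\Db(P_L)$. Representations of $P_L$ are the same as sheaves on $L(3,1)$ which are constructible for the triangulation. By \cite[Theorem 8.1.11]{ks}, their derived category embeds fully faithfully into the derived category of all sheaves.

Let $\mathcal{L}$ be the rank one local system given by a non-trivial character of $\mu_3$. Its conjugate is $\bar{\mathcal{L}}=\mathcal{L}^{-1}$, and $\mathcal{L}^{-2}$ is non-trivial. Since $\mu_3$ acts trivially on $H^*(S^3,\Cb)$, we have
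$$\Ext^*(\mathcal{L},\mathcal{L})=\Cb\oplus\Cb[-3],\qquad\Ext^*(\mathcal{L},\bar{\mathcal{L}})=H^*(L(3,1),\mathcal{L}^{-2})=0.$$
The lens space is a closed oriented $3$-manifold. Verdier duality therefore provides natural isomorphisms $\Hom(F,\mathcal{L}[3])\simeq\Hom(\mathcal{L},F)^{\vee}$ for $F\in\Db(P_L)$. Thus $\mathcal{L}$ is a $3$-spherical object. By \cite{st}, the twist
$$T(F)=\mathrm{cone}\big(\RHom(\mathcal{L},F)\otimes\mathcal{L}\to F\big)$$
is an autoequivalence of $\Db(P_L)$. It satisfies $T(\mathcal{L})\simeq\mathcal{L}[-2]$ and $T(\bar{\mathcal{L}})\simeq\bar{\mathcal{L}}$.

Let $\sigma$ be the image of the standard $t$-structure under $T$. Its heart contains $\mathcal{L}[-2]$ and $\bar{\mathcal{L}}$. If $\sigma$ were real, the heart would contain both $\mathcal{L}[-2]$ and $\mathcal{L}$, which is impossible.
\end{proof}

\subsection{Joining a $t$-structure to its conjugate}

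We now apply Section \ref{sec:paths} twice, using $Q_{k+1}=Q_k^+$.

\begin{proposition}\label{prop:doubling}
\begin{itemize}
\item[(a)] The groupoid $\Pi(Q_{13})$ contains a morphism $\alpha\colon\rho\to\bar\rho$ with $\bar\rho\neq\rho$.
\item[(b)] The groupoid $\Pi(Q_{14})$ contains a morphism $\beta\colon\nu\to\bar\nu$ with $\bar\nu\neq\nu$ and $\bar\beta\circ\beta=\id$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\sigma$ be as in Proposition \ref{prop:lens}, and put $\rho=\G_3(\sigma,\bar\sigma)$. Then $\bar\rho=\G_3(\bar\sigma,\sigma)$. This differs from $\rho$, because $\G_3$ is injective on objects. For (a) we may therefore take $\alpha=s_{\sigma,\bar\sigma}$.

For (b), put $\nu=\G_3(\rho,\rho)$. Its conjugate $\G_3(\bar\rho,\bar\rho)$ differs from $\nu$ for the same reason. Both $\alpha$ and $\bar\alpha^{-1}$ are morphisms from $\rho$ to $\bar\rho$, and we define
$$\beta=\G_3(\alpha,\bar\alpha^{-1}).$$
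Writing $\ell=\bar\alpha\circ\alpha$, we obtain
$$\bar\beta\circ\beta=\G_3(\bar\alpha\circ\alpha,\;\alpha^{-1}\circ\bar\alpha^{-1})=\G_3(\ell,\ell^{-1}),$$
which is the identity by Corollary \ref{cor:EH}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In this section $\Cc$ is as in Situation \ref{sit:real}. We will show in Section \ref{sec:cubes} that the derived categories of the varieties in Theorem \ref{main} contain $Q_k$. That theorem is therefore a special case of the statements below.

\subsection{Failure of contractibility}

We use the following elementary case of P.~A.~Smith's fixed point theorem.

\begin{lemma}\label{lemma:smith}
If a connected manifold $M$ has an involution without fixed points, then $H^j(M,\Zb/2)\neq0$ for some $j>0$.
\end{lemma}
\begin{proof}
Otherwise, the Gysin sequence of the double cover $M\to M/\{\pm1\}$ shows that the quotient has non-zero cohomology with coefficients in $\Zb/2$ in every non-negative degree. This is impossible for a manifold of finite dimension.
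\end{proof}

\begin{theorem}\label{thm:a}
If $\Cc$ contains $Q_{13}$, then conjugation preserves a connected component of $\Stab(\Cc)$ and acts on it without fixed points. This component is not contractible.
\end{theorem}
\begin{proof}
We apply the functors of Corollary \ref{cor:transfer} and Proposition \ref{prop:realisation} to the morphism $\alpha$ of Proposition \ref{prop:doubling}(a). Both functors are injective on objects and commute with conjugation. We obtain a point $x\in\Stab(\Cc)$ with $\bar x\neq x$, and a path from $x$ to $\bar x$.

The path shows that conjugation preserves the component of $x$. By Lemma \ref{lemma:rigid} this component contains no fixed point, and Lemma \ref{lemma:smith} applies.
\end{proof}

\subsection{Failure of asphericity}

\begin{theorem}\label{thm:b}
If $\Cc$ contains $Q_{14}$, then there is a component $C\subset\Stab(\Cc)$ as in Theorem \ref{thm:a}, such that conjugation lifts to an involution of the universal cover $\widetilde{C}$. We have $\pi_j(C)\neq0$ for some $j\geq2$.
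\end{theorem}
\begin{proof}
We argue in the same way with the morphism $\beta$ of Proposition \ref{prop:doubling}(b). This yields a point $x\neq\bar x$ and a path $b$ from $x$ to $\bar x$, such that the loop $\bar b\circ b$ is null-homotopic. As before, conjugation acts freely on the component $C$ of $x$.

We view $\widetilde{C}$ as the space of homotopy classes of paths $c$ starting at $x$. The map $c\mapsto\bar c\circ b$ lifts conjugation, so it has no fixed points. Its square sends $c$ to $c\circ\bar b\circ b=c$. By Lemma \ref{lemma:smith}, the simply connected manifold $\widetilde{C}$ is not acyclic. The Hurewicz theorem now gives $\pi_j(C)=\pi_j(\widetilde{C})\neq0$ for some $j\geq2$.
\end{proof}

\begin{porism}\label{porism}
The components constructed above contain a stability condition whose heart is the extension closure of a full exceptional collection.
\end{porism}
\begin{proof}
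Call a $t$-structure \emph{exceptional} if the simple objects of its heart can be ordered into an exceptional collection. The standard $t$-structure of $\Db(P_L)$ is exceptional, hence so is its image under the twist $T$. So is every bounded $t$-structure on a category generated by one exceptional object. The $t$-structures giving rise to the points $x$ above were obtained from these, and from their conjugates, by repeated gluing. Since gluing is a functor, it suffices to show that for exceptional $\sigma$ and $\tau$, the $t$-structure $\G(\sigma,\tau)$ is isomorphic in $\Pi$ to an exceptional one.

It is isomorphic to $\G(\sigma,\tau[-n])$ for every $n$. For $n\gg0$ and every simple $S'\in\Ac_\sigma$ we have $i^*j_*S'\in\tau[-n+1]$ and $i^!j_*S'=0$. By Theorem \ref{thm:bbd}(b), the simple objects of the heart of $\G(\sigma,\tau[-n])$ are then the objects $j_*S'$ and $i_*S[-n]$, where $S\in\Ac_\tau$ is simple. They can be ordered into an exceptional collection, because $\Ext^*(i_*S,j_*S')=0$.
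\end{proof}

\section{Cubes of line bundles}\label{sec:cubes}

It remains to exhibit commutative cubes in the derived categories of our varieties. All varieties, bundles and morphisms in this section are defined over $\Rb$. Since $Q_k$ is isomorphic to its opposite, the direction of the arrows plays no role.

\subsection{Toric Fano varieties}

\begin{proposition}\label{prop:toric}
For every $n\geq0$, the category $\Db((\mathbb{F}_1)^k\times\Pb^n)$ contains $Q_k$.
\end{proposition}
\begin{proof}
We regard $\mathbb{F}_1$ as the blow-up of $\Pb^2$ in a real point, with exceptional curve $E$ and hyperplane class $H$. The collection $(\Oc,\Oc(E),\Oc(H),\Oc(2H))$ is full and exceptional by \cite{orlov}, and $\Ext^*(\Oc,\Oc(E))$ is one-dimensional and concentrated in degree $0$.

The external product of $k$ copies of this collection with $(\Oc,\dots,\Oc(n))$ is a full exceptional collection. Consider the members whose first $k$ factors are $\Oc$ or $\Oc(E)$, and whose last factor is $\Oc$. By the K\"unneth formula they form a strong subcollection. Its endomorphism algebra is the $k$-th tensor power of the incidence algebra of $\{0<1\}$, which is the incidence algebra of $Q_k$.
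\end{proof}

\subsection{Flag varieties}

\begin{proposition}\label{prop:flag}
Let $B$ be a smooth projective variety with a full exceptional collection defined over $\Rb$, and let $W$ be a vector bundle of rank $N\geq2k+1$ on $B$. Then the derived category of the bundle of complete flags $q\colon\Fl(W)\to B$ contains $Q_k$. In particular, $\Db(\Fl_N)$ contains $Q_k$.
\end{proposition}
\begin{proof}
Let $0=W_0\subset W_1\subset\dots\subset W_N=q^*W$ be the tautological flag, and put $L_j=W_j/W_{j-1}$. For $1\leq i\leq k$ and $I\subset\{1,\dots,k\}$ we define
$$\omega_i=L_{2i-1}\otimes L_{2i}^{-1},\qquad\omega_I=\bigotimes_{i\in I}\omega_i.$$
We fix a member $F$ of the exceptional collection on $B$, and put $E_I=q^*F\otimes\omega_I[\,|I|\,]$.

\emph{Step 1.} The objects $E_I$ belong to a full exceptional collection. Indeed, $\Fl(W)$ is a tower of projective bundles over $B$, whose $j$-th stage has fibre $\Pb^{N-j}$ and tautological line bundle $L_j$. For each $j<N$ choose a set $A_j$ of $N-j+1$ consecutive integers. By \cite{orlov}, the objects
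$$q^*F'\otimes L_1^{a_1}\otimes\dots\otimes L_{N-1}^{a_{N-1}},\qquad a_j\in A_j,$$
form a full exceptional collection in a suitable order, where $F'$ runs through the collection on $B$. Each $A_j$ has at least two elements. We may therefore arrange that $A_j\supset\{0,1\}$ for odd $j$, and $A_j\supset\{-1,0\}$ for even $j$. As $2k\leq N-1$, the collection then includes every $E_I$ up to shift.

\emph{Step 2.} If $I\not\subset J$, then $\Ext^*(E_I,E_J)=0$. To see this, write $\omega_J\otimes\omega_I^{-1}=\bigotimes_jL_j^{a_j}$. Then $(a_{2i-1},a_{2i})=(c_i,-c_i)$ with $c_i\in\{-1,0,1\}$ for $i\leq k$, and $a_j=0$ for $j>2k$. By Bott's theorem \cite{bott}, such a line bundle has no cohomology on the fibres of $q$ if the sequence $(a_j+j)_{1\leq j\leq N}$ has a repeated entry.

Let $i$ be the largest index with $c_i=-1$, which exists by assumption. Then $a_{2i}+2i=2i+1$, and $a_{2i+1}\in\{0,1\}$. If $a_{2i+1}=0$, the entry $2i+1$ occurs again at $j=2i+1$. If $a_{2i+1}=1$, then $i<k$ and $a_{2i+2}=-1$, so it occurs again at $j=2i+2$. In both cases $Rq_*(\omega_J\otimes\omega_I^{-1})=0$.

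\emph{Step 3.} Forgetting $W_1,W_3,\dots,W_{2k-1}$ exhibits $\Fl(W)$ as the fibre product of $k$ many $\Pb^1$-bundles over a bundle of partial flags. Their relative canonical bundles are the $\omega_i$. By the K\"unneth formula we have $Rq_*\omega_A\simeq\Oc_B[-|A|\,]$ for every subset $A$, and a generator is given by the cup product of the generators $e_i\in H^1(\Fl(W),\omega_i)$ with $i\in A$.

For $I\subset J$ it follows that $\Ext^*(E_I,E_J)$ is one-dimensional and concentrated in degree $0$. It also follows that a composition of non-zero morphisms $E_I\to E_J\to E_{J'}$ is non-zero. Choose non-zero real morphisms $g_J\colon E_\emptyset\to E_J$, and let $g_{JI}\colon E_I\to E_J$ be the unique morphism with $g_{JI}\circ g_I=g_J$. Then $g_{J'J}\circ g_{JI}=g_{J'I}$. These generators identify the real endomorphism algebra of $\bigoplus_IE_I$ with the incidence algebra of $Q_k$.
\end{proof}

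This completes the proof of Theorem \ref{main}.

\begin{corollary}\label{cor:more}
Let $X$ be $(\mathbb{F}_1)^{14}\times\Pb^n$, or the full flag variety of a simple complex algebraic group of rank at least $29$. Then $\Stab(X)$ has a connected component whose universal cover is not contractible.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:b} it suffices to show that $\Db(X)$ contains $Q_{14}$. In the first case this is Proposition \ref{prop:toric}.

In the second case, let $G$ be the split simply connected real form of the group. It is of classical type, so it has a parabolic subgroup $H$ whose Levi factor has derived group $\SL_{29}$. The standard representation of $\SL_{29}$ extends to $H$, since its highest weight is the restriction of a fundamental weight of $G$. This defines a vector bundle $W$ of rank $29$ on $G/H$ with $\Fl(W)\simeq X$. By a theorem of Samokhin--van der Kallen \cite{svdk}, the variety $G/H$ has a full exceptional collection which is defined over $\Zb$. Hence Proposition \ref{prop:flag} applies.
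\end{proof}

\end{document}
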